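\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\singc}{\mathrm{sc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\din}{\delta_{\mathrm{in}}}
\newcommand{\dout}{\delta_{\mathrm{out}}}
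\allowdisplaybreaks

\title[Decaying quasi-periodic potentials]{The threshold for singular continuous spectrum of Schr\"odinger operators with decaying quasi-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study half-line Schr\"odinger operators with potentials $(1+x)^{-\gamma}W(\omega x)$, where $W$ is real analytic on the torus $\T^d$, $d\ge2$. These are infinite sums of Wigner--von Neumann terms, with a dense set of resonant energies. For almost every $\omega$ we find a sharp transition at $\gamma=1-1/d$. Above this value there is no singular continuous spectrum, and all embedded eigenvalues are resonant. Below it, for a dense set of $W$ of mean zero, the singular continuous and the absolutely continuous spectrum both equal $[0,\infty)$. For Fourier coefficients of size $e^{-h|n|^\rho}$, the transition is at $\gamma=(d-1)/(d-1+\rho)$.
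\end{abstract}

\maketitle

\section{Introduction}

This paper determines when a decaying quasi-periodic potential can produce singular continuous spectrum. It has been known since von Neumann and Wigner~\cite{WvN} that a single oscillating term $\lambda x^{-\gamma}\cos(\alpha x+\phi)$ can create an eigenvalue at the resonant energy $\alpha^2/4$, inside the absolutely continuous spectrum. We consider superpositions of such terms,
\begin{equation}\label{V}
V(x)=\frac{W(\omega x)}{(1+x)^{\gamma}},\qquad W(\vartheta)=\sum_{n\in\Z^d}\hat W(n)e^{in\cdot\vartheta},
\end{equation}
where $W$ is a real function on $\T^d=\R^d/2\pi\Z^d$, $\omega\in\R^d$ and $d\ge2$. The resonant energies form the countable set
\[
S=\{E_k\mid k\in\Z^d\},\qquad E_k=\tfrac14(k\cdot\omega)^2,
\]
which is dense in $[0,\infty)$ when $\omega$ has rationally independent entries.

If $W$ is a trigonometric polynomial, a theorem of Lukic~\cite{Lukic13} shows that for every $\gamma>0$ there is no singular continuous spectrum, and that the positive eigenvalues lie in a finite subset of $S$. Eigenvalues at higher order resonances were constructed in \cite{Lukic13} and, in the discrete setting, by Kr\"uger~\cite{Kruger}. Infinite sums were treated in \cite{Lukic14}. For smooth $W$, the results there show that the absolutely continuous spectrum is $[0,\infty)$ and that the singular part of the spectral measure is carried by a set of Hausdorff dimension zero. They leave open whether this singular part can have a continuous component. The extensions to periodic backgrounds \cite{LukicOng} and to Dirac operators \cite{Gwaltney} likewise give dimension bounds for infinite sums.

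Decay alone decides the question only for $\gamma\ge1$. Kiselev~\cite{Kiselev} proved that $V(x)=O(1/x)$ excludes singular continuous spectrum, and that any slower rate allows it. This solved a problem of Simon~\cite{Simon00}; see also Denisov~\cite{Denisov} for $L^2$ potentials. Denisov's examples come from inverse spectral theory, and Kiselev's are defined piecewise in terms of their own Pr\"ufer angles. In \eqref{V}, by contrast, all frequencies lie in a prescribed finitely generated group, and every term has a constant phase and the same envelope on the whole half-line.

We will see that the answer depends on the decay rate, the smoothness of $W$ and the number of frequencies. We write $|n|=\max_i|n_i|$.

\begin{defn}
We say that $\omega\in\DC(\tau)$ if $|n\cdot\omega|\ge c|n|^{-\tau}$ for some $c>0$ and all $n\in\Z^d\setminus\{0\}$. If this holds for some $\tau$, then $\omega$ is \emph{Diophantine}, and $\tau(\omega)$ denotes the infimum of such $\tau$. One always has $\tau(\omega)\ge d-1$, and $\omega$ is of \emph{Roth type} if $\tau(\omega)=d-1$.
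\end{defn}

Lebesgue almost every $\omega$ is of Roth type.

\begin{defn}
For $\rho,h>0$, let $\mathcal A_{\rho,h}$ be the Banach space of real functions on $\T^d$ with
\[
\|W\|_h=\sum_{n\in\Z^d}|\hat W(n)|e^{h|n|^\rho}<\infty,
\]
and let $\mathcal A^0_{\rho,h}$ be the subspace on which $\hat W(0)=0$.
\end{defn}

The union of the spaces $\mathcal A_{1,h}$ consists of all real analytic functions. The values $\rho<1$ give Gevrey classes, and $\rho>1$ gives classes of entire functions.

Let $H$ be the self-adjoint operator $-d^2/dx^2+V$ on $L^2(0,\infty)$ with the boundary condition $u'(0)\sin\theta=u(0)\cos\theta$, $\theta\in[0,\pi)$. Let $u_E$ be the solution of
\begin{equation}\label{eq}
-u''+Vu=Eu
\end{equation}
with $u_E(0)=\sin\theta$, $u_E'(0)=\cos\theta$. The spectral measure $\mu$ of $H$ is normalized so that $f\mapsto\int fu_E\,dx$ is unitary onto $L^2(d\mu)$. In particular,
\begin{equation}\label{mass}
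\mu(\{E\})=\|u_E\|_{L^2(0,\infty)}^{-2}.
\end{equation}

Our first theorem gives a range of $\gamma$ in which the picture found in \cite{Lukic13} survives a dense set of resonances. It allows more general envelopes than \eqref{V}.

\begin{thm}\label{T1}
Let $\omega\in\DC(\tau)$, $W\in\mathcal A_{\rho,h}$ and
\[
\frac{\tau}{\tau+\rho}\le\gamma<1.
\]
Let $V(x)=g(x)W(\omega x)+V_1(x)$, where $g$ and $V_1$ are real, $V_1\in L^1(0,\infty)$, $g(x)\to0$ as $x\to\infty$, and $\Var(g,[x,\infty))\le C(1+x)^{-\gamma}$. Then for every $\theta$, the measure $\mu$ is equivalent to Lebesgue measure on $(0,\infty)\setminus S$. Consequently,
\begin{enumerate}[\rm(i)]
\item $\sigma_\ac(H)=[0,\infty)$;
\item $\sigma_\singc(H)=\emptyset$;
\item every positive eigenvalue of $H$ belongs to $S$.
\end{enumerate}
\end{thm}

Our main result is that this picture breaks down for slower decay.

\begin{thm}\label{T2}
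Let $\omega\in\R^d$ be of Roth type, let $\rho,h>0$, $\theta\in[0,\pi)$, and
\[
0<\gamma<\frac{d-1}{d-1+\rho}.
\]
Then for a dense set of $W\in\mathcal A^0_{\rho,h}$, the operator with potential \eqref{V} satisfies
\[
\sigma_\singc(H)=\sigma_\ac(H)=[0,\infty).
\]
\end{thm}

Thus, for almost every $\omega$, the critical decay exponent is
\[
\gamma_c=\frac{d-1}{d-1+\rho},\qquad\text{and for analytic $W$,}\qquad \gamma_c=1-\frac1d.
\]
As $\rho\to\infty$, $\gamma_c$ tends to the value $0$ given by Lukic's theorem. As $\rho\to0$ or $d\to\infty$, it tends to the value $1$ given by Kiselev's theorem.

If $\omega\in\DC(d-1)$, Theorem~\ref{T1} also covers $\gamma=\gamma_c$. For example, there is a real analytic $W$ on $\T^2$ for which $(1+x)^{-\gamma}W(x,\sqrt2\,x)$, $\gamma>0$, produces singular continuous spectrum if and only if $\gamma<\frac12$. For the remaining frequencies of Roth type, we do not decide the case $\gamma=\gamma_c$.

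The exponent in Theorem~\ref{T1} is in fact optimal for every Diophantine vector, in the following sense.

\begin{thm}\label{T3}
Let $\omega$ be Diophantine, let $\rho,h>0$, $\theta\in[0,\pi)$ and $0<\gamma<\tau(\omega)/(\tau(\omega)+\rho)$. Then for a dense set of $W\in\mathcal A^0_{\rho,h}$, the operator with potential \eqref{V} has an eigenvalue in $(0,\infty)\setminus S$.
\end{thm}

\begin{remark}
Let $\gamma>\frac12$, $\theta=0$, $W\in\mathcal A^0_{\rho,h}$, and let $\omega$ be of Roth type. Then \eqref{V} is conditionally integrable and belongs to $L^p$ for some $p<2$. By Christ--Kiselev~\cite{CK}, the M{\o}ller wave operators exist, and they are asymptotically complete exactly when $\sigma_\singc(H)=\emptyset$. So in the range $\gamma>\frac12$, the exponent $\gamma_c$ is also the threshold for asymptotic completeness. In particular, completeness can fail for analytic $W$ as soon as $d\ge3$.
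\end{remark}

Here is an informal explanation of the threshold. Put
\[
\kappa=\frac{1-\gamma}{\gamma}.
\]
At distance $s$ from a resonance $E_k$, the $k$-th term of the potential acts as a barrier of length about $s^{-1/\gamma}$, across which solutions grow or decay by a factor $\exp(cs^{-\kappa})$. For a single term with $\gamma>\frac12$, this effect was analyzed by Simonov~\cite{Simonov}. A second resonance $k'$ at that distance has $|k'|\gtrsim s^{-1/(d-1)}$, so its term is felt only at lengths exponential in $|k'|^\rho$. It can take over a state confined by the first barrier only if that state lives long enough, and this requires $\kappa\ge\rho/(d-1)$.

The proof of Theorem~\ref{T1} combines higher order averaging, in the spirit of \cite{HarrisLutz,Lukic13,Lukic14}, with the Borel--Cantelli argument used by Avila~\cite{Avila} for the almost Mathieu operator. For Theorem~\ref{T2} we follow Kiselev's plan \cite{Kiselev} of repeatedly replacing each embedded eigenvalue by two eigenvalues of half the mass. His splitting potentials are not of the form \eqref{V}, so we need another mechanism. We use one new Fourier coefficient to create a second state behind the old barrier. Tunneling through the barrier splits the level in two, and a further coefficient keeps the second level from leaking. The parameters are chosen by a topological argument. The estimates all come from one monotone quadratic form, which plays the role of Lavine's positive commutator \cite{Lavine}.

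Section~\ref{S2} collects arithmetic facts, and Section~\ref{S3} contains the averaging procedure. Theorem~\ref{T1} is proved in Section~\ref{S4}. Section~\ref{S5} describes solutions at and near a resonance, and Section~\ref{S6} proves Theorems~\ref{T2} and~\ref{T3}.

\section{Small divisors}\label{S2}

From now on we fix $\omega\in\DC(\tau)$, $\gamma\in(0,1)$ and $\rho,h,R>0$, and we only consider $W$ with $\|W\|_h\le R$. Positive constants $c,C$ may depend on these data, on other fixed exponents, and on a compact interval of positive energies. We write $A\asymp B$ if $cB\le A\le CB$. The Diophantine condition gives
\begin{equation}\label{div}
|(k-n)\cdot\omega|^{-1}\le C|k|^\tau(1+|n|)^\tau,\qquad k\ne0,\quad n\ne k.
\end{equation}

\begin{defn}
Given $\nu>0$, a vector $m\in\Z^d$ is \emph{short} if $m\cdot\omega>0$ and $|m|\le(m\cdot\omega)^{-\nu}$.
\end{defn}

\begin{lemma}\label{Lshort}
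\begin{enumerate}[\rm(i)]
\item If $\nu>1/\tau(\omega)$, there are short vectors $m$ with $m\cdot\omega$ arbitrarily small.
\item If $\omega$ is of Roth type and $\nu>1/(d-1)$, then for every small enough $\delta>0$ there is a short $m$ with $\delta\le m\cdot\omega\le2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) holds because $\omega\notin\DC(1/\nu)$. For (ii), the pigeonhole principle gives $n$ with $0<n\cdot\omega\le\delta$ and $|n|\le C\delta^{-1/(d-1)}$. Let $m=\lceil\delta/(n\cdot\omega)\rceil n$. Then $\delta\le m\cdot\omega\le2\delta$, and for every $\tau'>d-1$,
\[
|m|\le C_{\tau'}\delta|n|^{\tau'+1}\le C'_{\tau'}\delta^{1-(\tau'+1)/(d-1)}.
\]
This is at most $(2\delta)^{-\nu}$ if $\tau'$ is close to $d-1$ and $\delta$ is small.
\end{proof}

The second order energy shift at the resonance $k$ will be governed by
\[
\Gamma_k(W)=\sum_{n\ne k}\frac{|\hat W(n)|^2}{(k-n)\cdot\omega}.
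\]
By \eqref{div}, this is a continuous function of $W$. It is large just to the right of a resonance whose coefficient is nonzero.

\begin{lemma}\label{LGamma}
There is $s_0>0$ with the following property. If $k\ne0$, $m$ is short and
\[
s=m\cdot\omega\le\min\{s_0,\ |\hat W(k)|^4,\ |k|^{-3\tau}\},
\]
then $\Gamma_{k+m}(W)>1$.
\end{lemma}

\begin{proof}
The term $n=k$ of $\Gamma_{k+m}(W)$ is at least $s^{-1/2}$. Let $M=s^{-1/(2\tau)}\ge|k|$. If $|n|\le M$ and $n\ne k$, then $|(k-n)\cdot\omega|\ge cs^{1/2}\ge2s$. By \eqref{div}, these terms contribute $O(|k|^\tau)=O(s^{-1/3})$. The terms with $|n|>M$ contribute $O(|k+m|^\tau e^{-hM^\rho})=O(1)$, since $|k+m|\le M+s^{-\nu}$.
\end{proof}

\section{Pr\"ufer variables and averaging}\label{S3}

All solutions below are real. To a solution $u$ of $u''=Uu$ we associate the complex function
\[
\bu=u'+iu,
\]
whose modulus and argument are Pr\"ufer variables. Boldface will always have this meaning. The transfer matrix $T(b,a)\colon\bu(a)\mapsto\bu(b)$ is a real-linear map of $\mathbb C$ with determinant $1$. If $U$ is uniformly locally integrable, then
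\begin{equation}\label{local}
\int_a^{a+1}u^2\asymp|\bu(x)|^2,\qquad a\le x\le a+1.
\end{equation}
The Wronskian $[f,\tilde f]=f'\tilde f-f\tilde f'$ equals $|\bff||\tilde\bff|\sin(\arg\tilde\bff-\arg\bff)$. If $f''=Uf$ and $\tilde f''=\tilde U\tilde f$, then
\begin{equation}\label{wr}
[f,\tilde f]'=(U-\tilde U)f\tilde f.
\end{equation}

A solution which is almost monotone is stable under perturbations, however strongly it decays.

\begin{lemma}\label{Lstab}
Let $|U|\le C$ and $|\tilde U-U|\le\delta$ on $[a,b]$, and let $N\ge\max\{1,b-a\}$. Let $f''=Uf$, $f\not\equiv0$, and suppose that $|\bff(x_2)|\le N|\bff(x_1)|$ whenever $a\le x_1\le x_2\le b$. Let $\tilde f''=\tilde U\tilde f$ with $\tilde\bff(b)=\bff(b)$. If $\delta N^4$ is small enough, then
\[
|\tilde\bff-\bff|\le C\delta N^4|\bff|\quad\text{on }[a,b].
\]
The same holds if instead $|\bff(x_1)|\le N|\bff(x_2)|$ for $x_1\le x_2$ and $\tilde\bff(a)=\bff(a)$.
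\end{lemma}

\begin{proof}
Let $[x_0,b]\subset[a,b]$ be the largest interval on which $\frac12\le|\tilde\bff|/|\bff|\le2$. On it, \eqref{wr} gives $|[f,\tilde f](x)|\le2\delta N^3|\bff(x)|^2$, so by continuity $|\arg\tilde\bff-\arg\bff|\le C\delta N^3$. Since $(\log|\bff|)'=\frac12(1+U)\sin(2\arg\bff)$, and similarly for $\tilde f$, we get $\bigl|\log(|\tilde\bff|/|\bff|)\bigr|\le C\delta N^4$ on $[x_0,b]$. This forces $x_0=a$ and proves the estimate. The second statement follows by reflection.
\end{proof}

We now remove the nonresonant oscillations from \eqref{eq}, keeping track of the small divisors. Set
\[
p=\lceil1/\gamma\rceil\ge2,\qquad h_j=2^{-(\rho+1)j}h,\qquad h_*=h_p.
\]

\begin{lemma}\label{Lnf}
Let $V(x)=g(x)W(\omega x)+V_1(x)$ with $g$ real and locally absolutely continuous. Let $E=\eta^2/4$, with $\eta$ in a compact subset of $(0,\infty)$. Let $k\in\Z^d$ and $s=\eta-k\cdot\omega$, and suppose that $D\ge1$ satisfies
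\begin{equation}\label{D}
|\eta-n\cdot\omega|^{-1}\le De^{h_*|n|^\rho}
\end{equation}
for all $n\ne k$. On any interval on which $|g|\le c/D$, there is a substitution
\begin{equation}\label{subst}
\tfrac2\eta u'+iu=Q(x)\bigl(e^{ik\cdot\omega x/2}y\bigr)
\end{equation}
which transforms \eqref{eq} into
\begin{equation}\label{nf}
y'=i\bigl(\tfrac s2+\alpha(g)\bigr)y+\beta(g)\bar y+\mathcal E(x)y .
\end{equation}
Here $Q(x)$ and $\mathcal E(x)$ are real-linear maps of $\mathbb C$, $Q(x)$ depends continuously on $W$, and
\begin{equation}\label{err}
\|Q(x)-1\|\le\tfrac12,\qquad \|\mathcal E\|\le C\bigl(D|g'|+D^p|g|^{p+1}+|V_1|\bigr).
\end{equation}
The polynomials $\alpha(g)=\sum_{j=1}^p\alpha_jg^j$ and $\beta(g)=\sum_{j=1}^p\beta_jg^j$ have constant coefficients, with $\alpha_j\in\R$ and
\begin{gather}
|\alpha_j|\le CD^{j-1},\qquad|\beta_j|\le CD^{j-1}e^{-h_*|k|^\rho},\label{coef}\\
\alpha_1=-\frac{\hat W(0)}\eta,\qquad\beta_1=\frac{i\hat W(k)}\eta,\qquad\alpha_2=-\frac1{\eta^2}\sum_{n\ne k}\frac{|\hat W(n)|^2}{\eta-n\cdot\omega}.\label{low}
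\end{gather}
There are two variants.
\begin{enumerate}[\rm(a)]
\item If $\hat W(n)=0$ for $|n|>M$, then \eqref{D} is only needed for $|n|\le pM$.
\item If \eqref{D} holds for all $n\in\Z^d$, then \eqref{subst}--\eqref{err} can be achieved with $k=0$, $\beta=0$ and $\alpha$ real.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf C$ denote complex conjugation. The function $w=\frac2\eta u'+iu$ satisfies
\[
w'=\frac{i\eta}2w+g(x)A(\omega x)w+\frac{iV_1}\eta(\mathsf C-1)w,\qquad A=\frac{iW}\eta(\mathsf C-1).
\]
Write a function on $\T^d$ with values in the real-linear maps of $\mathbb C$ as $F=F^0+F^1\mathsf C$, with $F^0,F^1$ complex valued. Put $\|F\|_a=\|F^0\|_a+\|F^1\|_a$, so that $\|F\tilde F\|_{2^{-\rho}a}\le\|F\|_a\|\tilde F\|_a$. With $\partial_\omega=\omega\cdot\nabla$, define
\begin{align*}
\mathcal LF&=\partial_\omega F-\tfrac{i\eta}2F+F\tfrac{i\eta}2=\partial_\omega F^0+\bigl((\partial_\omega-i\eta)F^1\bigr)\mathsf C,\\
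\Pi F&=\widehat{F^0}(0)+\widehat{F^1}(k)e^{ik\cdot\vartheta}\mathsf C.
\end{align*}
On Fourier modes, $\mathcal L$ acts as multiplication by $in\cdot\omega$ in the first component and by $i(n\cdot\omega-\eta)$ in the second. Starting from $Q_0=1$, define for $1\le j\le p$
\[
F_j=AQ_{j-1}-\sum_{l=1}^{j-1}Q_lB_{j-l},\qquad B_j=\Pi F_j,\qquad\mathcal LQ_j=F_j-B_j,\qquad\Pi Q_j=0.
\]
By induction, \eqref{D} and the Diophantine condition give
\begin{equation}\label{ind}
\|B_j\|_{2h_j}\le\|F_j\|_{2h_j}\le CD^{j-1},\qquad\|Q_j\|_{h_j}\le CD^j.
\end{equation}
Treating $g$ as a parameter, let $Q=\sum_{j=0}^pg^jQ_j$, $B=\sum_{j=1}^pg^jB_j$ and $\mathcal R=gAQ-\mathcal LQ-QB$. By construction, $\mathcal R$ contains only the powers $g^j$ with $p<j\le2p$, with coefficients $O(D^{j-1})$. For $|g|\le c/D$ we therefore have, pointwise on $\T^d$,
\[
\|Q-1\|\le\tfrac12,\qquad\|\partial_gQ\|\le CD,\qquad\|\mathcal R\|\le CD^p|g|^{p+1}.
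\]
Now evaluate at $g=g(x)$, $\vartheta=\omega x$, and set $w=QY$. Then
\[
Y'=\bigl(\tfrac{i\eta}2+B\bigr)Y+Q^{-1}\bigl(\mathcal R-g'\partial_gQ+\tfrac{iV_1}\eta(\mathsf C-1)Q\bigr)Y.
\]
Writing $B_j=i\alpha_j+\beta_je^{ik\cdot\vartheta}\mathsf C$ and $Y=e^{ik\cdot\omega x/2}y$, we obtain \eqref{nf} and \eqref{err}. The bounds \eqref{coef} follow from \eqref{ind}.

To see that the $\alpha_j$ are real, take real traces in $Q^{-1}\mathcal R=gQ^{-1}AQ-Q^{-1}\mathcal LQ-B$. We have $\tr A=0$ and $\tr(Q^{-1}\mathcal LQ)=\partial_\omega\log\det Q$, while $\tr B=-2\Im\alpha(g)$ does not depend on $\vartheta$. Averaging over $\T^d$ gives $\Im\alpha(g)=O(g^{p+1})$ as $g\to0$, hence $\Im\alpha_j=0$.

The formulas for $\alpha_1,\beta_1$ follow from $F_1=A$. Moreover,
\[
Q_1^0=-\frac1\eta\sum_{n\ne0}\frac{\hat W(n)}{n\cdot\omega}e^{in\cdot\vartheta},\qquad Q_1^1=\frac1\eta\sum_{n\ne k}\frac{\hat W(n)}{n\cdot\omega-\eta}e^{in\cdot\vartheta}.
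\]
The function $(Q_1B_1)^0$ has mean zero because $\Pi Q_1=0$, and $WQ_1^0$ has mean zero by the symmetry $n\mapsto-n$. So $i\alpha_2$ is the mean of $\frac i\eta W\overline{Q_1^1}$, which proves \eqref{low}.

For (a), note that $F_j$ has degree at most $jM$. For (b), repeat the construction with $\Pi F=\widehat{F^0}(0)$.
\end{proof}

We will often use that $|y|\asymp|\bu|$ in \eqref{subst}.

\section{Proof of Theorem~\ref{T1}}\label{S4}

We will show that solutions are bounded unless $E$ is extremely close to infinitely many resonances, and that $\mu$ gives no weight to such energies. The second step uses the following version of a known estimate (compare \cite{JL,Avila}).

\begin{lemma}\label{Lmeas}
Let $V$ be as in Theorem~\ref{T1}, let $E$ lie in a compact set, and let $K=\sup_{0\le x\le1/\delta}\|T(x,0)\|$ at energy $E$. If $3\delta K^2\le1$, then $\mu([E-\delta,E+\delta])\le CK^4\delta$.
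\end{lemma}

\begin{proof}
Let $L=1/(3\delta K^2)\in[1,1/\delta]$, and let $\|\cdot\|$ be the norm in $L^2(0,L)$. By variation of constants, $u_{\tilde E}=u_E+(E-\tilde E)\mathcal Ku_{\tilde E}$, where $\mathcal K$ is an integral operator whose kernel is bounded by $K^2$. For $|\tilde E-E|\le\delta$ we have $\|(E-\tilde E)\mathcal K\|\le\frac13$. Hence $\|u_{\tilde E}-u_E\|\le\frac12\|u_E\|$ and $\int_0^Lu_Eu_{\tilde E}\ge\frac12\|u_E\|^2$. Parseval's identity for $u_E\chi_{[0,L]}$ now gives $\mu([E-\delta,E+\delta])\le4\|u_E\|^{-2}$. Finally, $\|u_E\|^2\ge cLK^{-2}$ by \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Replacing $g(x)$ by $\int_0^1g(x+t)\,dt$ changes $V$ by an $L^1$ function. So we may assume that $g$ is locally absolutely continuous, with
\[
|g(x)|\le\int_x^\infty|g'|\le C(1+x)^{-\gamma}.
\]
We parametrize positive energies by $\eta=2\sqrt E$, and regard $\mu$ as a measure in $\eta$. Let
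\[
I_k=\{\eta>0\mid|\eta-k\cdot\omega|<e^{-h_*|k|^\rho}\},
\]
and let $Z$ be the set of points which lie in infinitely many $I_k$. It has zero Lebesgue measure.

If $\eta\notin Z$ and $\eta^2/4\notin S$, then \eqref{D} holds for all $n$ with some finite $D$. By Lemma~\ref{Lnf}(b), $|(\log|y|)'|\le\|\mathcal E\|$ for large $x$. This is integrable because $(p+1)\gamma>1$, so all solutions are bounded. By subordinacy theory \cite{GP,Behncke,Stolz}, $\mu$ is equivalent to Lebesgue measure on the set of energies at which all solutions are bounded. In particular $\sigma_\ac(H)=[0,\infty)$. So far, we have not used the lower bound on $\gamma$.

It remains to prove that $\mu$ gives no weight to the nonresonant points of $Z$. Fix a compact interval $I\subset(0,\infty)$. Let $\eta=k\cdot\omega\in I$ and let $D$ satisfy \eqref{D} for $n\ne k$. Lemma~\ref{Lnf} applies, with $s=0$, for $x\ge X=(CD)^{1/\gamma}$. By \eqref{err} and \eqref{coef},
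\[
\int_X^\infty\|\mathcal E\|\le C\bigl(DX^{-\gamma}+D^pX^{1-(p+1)\gamma}+1\bigr)\le CD^\kappa,\qquad|\beta(g)|\le Ce^{-h_*|k|^\rho}.
\]
For $x\ge X$ we use $|(\log|y|)'|\le|\beta(g)|+\|\mathcal E\|$. On $[0,X]$, the logarithm of $|\frac2\eta u'+iu|$ changes by at most $C\int_0^X|V|\le CX^{1-\gamma}\le CD^\kappa$. Therefore, at energy $E_k$,
\begin{equation}\label{growth}
\log\|T(x,0)\|\le C_1D^\kappa,\qquad0\le x\le e^{h_*|k|^\rho},
\end{equation}
where $C_1$ depends on $I$ but not on $k$.

Choose $\varepsilon>0$ with $C_1\varepsilon^\kappa\le h_*/8$. By \eqref{div}, there is $n_0$, independent of $k$, such that
\[
|(k-n)\cdot\omega|^{-1}\le\varepsilon|k|^\tau e^{h_*|n|^\rho},\qquad|n|>n_0,\quad n\ne k.
\]
Let $I'\subset I$ be a compact interval which contains none of the finitely many points $n\cdot\omega$ with $|n|\le n_0$. If $k\cdot\omega\in I'$ and $|k|$ is large, then $D=\varepsilon|k|^\tau$ satisfies \eqref{D} for $n\ne k$. The hypothesis on $\gamma$ says exactly that $\tau\kappa\le\rho$, so the right-hand side of \eqref{growth} is at most $h_*|k|^\rho/8$. Lemma~\ref{Lmeas}, with $\delta=Ce^{-h_*|k|^\rho}$, yields
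\[
\mu(I_k)\le Ce^{-h_*|k|^\rho/2}.
\]
This is summable in $k$. By the Borel--Cantelli lemma, $\mu(Z\cap\operatorname{int}I')=0$. Countably many such intervals cover all nonresonant $\eta>0$, so $\mu$ is equivalent to Lebesgue measure on $(0,\infty)\setminus S$. Since $S$ is countable and the negative spectrum is discrete, (ii) and (iii) follow.
\end{proof}

\section{Solutions near a resonance}\label{S5}

In the rest of the paper, $V$ is given by \eqref{V}, $g(x)=(1+x)^{-\gamma}$, and $W$ belongs to the ball
\[
\mathcal B=\{W\in\mathcal A^0_{\rho,h}\mid\|W\|_h\le R\}.
\]
Under the hypotheses of either Theorem~\ref{T2} or Theorem~\ref{T3}, we have $\kappa\,\tau(\omega)>\rho$. We can therefore fix exponents with
\[
\nu>\frac1{\tau(\omega)},\qquad\rho\nu<\kappa_1<\kappa_2<\kappa_3<\kappa_4<\kappa.
\]
Short vectors are understood with respect to this $\nu$. We also set
\[
X_k=|k|^{(p+2)\tau/\gamma},\qquad L_1=\frac3{\gamma(1-\gamma)},\qquad L_2=5+\frac{1+2\kappa}{\kappa-\kappa_4}.
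\]
If $\|T(b,a)\|>1$, the \emph{most contracted solution} on $[a,b]$ is the solution with $|\bv(a)|=1$ and $|\bv(b)|=\|T(b,a)\|^{-1}$. Up to sign, it is unique and depends continuously on the potential.

\begin{lemma}\label{Lkey}
For every compact interval $I\subset(0,\infty)$ there is $K(I)$ with the following property. Let $W\in\mathcal B$ and suppose that
\begin{equation}\label{trap}
k\cdot\omega\in I,\qquad|k|\ge K(I),\qquad\Gamma_k(W)>1,\qquad\lambda:=|\hat W(k)|>0.
\end{equation}
Put $\ell=\lambda^{-L_1}$ and $G(x)=\ell^3\exp(-(x/\ell)^{1-\gamma})$.
\begin{enumerate}[\rm(i)]
\item At energy $E_k$ there is a solution $\varphi$ with $|\bphi(X_k)|=1$ such that
\begin{gather}
|\bphi(x)|\le G(x),\qquad|\bphi(x)|\le x^2|\bphi(a)|\qquad(X_k\le a\le x),\label{phi1}\\
\lambda^{-1/5}\le\int_{X_k}^\infty\varphi^2\le\ell^8.\label{phi2}
\end{gather}
\item Let $m$ be short, with $s=m\cdot\omega\le\lambda^{L_2}$, and put $B=s^{-\kappa_4}$. Then $s^{-1/\gamma}\le X_{k+m}\le s^{-C}$. At energy $E_{k+m}$, every solution satisfies
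\begin{equation}\label{max}
|\bu(x)|\le x\max\{a|\bu(a)|,\ b|\bu(b)|\},\qquad X_k\le a\le x\le b\le X_{k+m}.
\end{equation}
Moreover, $\|T(X_{k+m},X_k)\|\ge e^B$, and the most contracted solution on $[X_k,X_{k+m}]$ obeys
\begin{equation}\label{v1}
|\bv(x)|\le G(x)+e^{-B},\qquad X_k\le x\le X_{k+m}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We treat both parts together, with $m=0$, $s=0$, $X'=\infty$ in (i) and $X'=X_{k+m}$ in (ii). Let $\eta=k\cdot\omega+s$. The notation $o(\cdot)$ refers to $|k|\to\infty$ and is uniform in $W$, $m$ and $x$. Since $\lambda\le Re^{-h|k|^\rho}$, both $\lambda$ and $s$ are smaller than any fixed power of $1/|k|$.

\emph{Averaging.} In case (i), \eqref{div} shows that Lemma~\ref{Lnf} applies with $D=C|k|^\tau$.

In case (ii), let $M=s^{-1/(2\tau)}\ge|k|$. From $cs^{-1/\tau}\le|m|\le s^{-\nu}$ we get the stated bounds on $X'$. Remove the modes $|n|>M$ from $W$ and put them into $V_1$. Then $|V_1|\le Re^{-hM^\rho}g\le|g'|$ on $[0,X']$. For $|n|\le pM$, $n\ne k$, we have $|(k-n)\cdot\omega|\ge cs^{1/2}\ge2s$. So Lemma~\ref{Lnf}(a) applies, again with $D=C|k|^\tau$. The sum in \eqref{low} differs from $\Gamma_k(W)$ by $O(s|k|^{2\tau}+|k|^\tau e^{-hM^\rho})=o(1)$.

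In both cases, therefore, \eqref{nf} holds for $X_k\le x\le X'$, with
\begin{equation}\label{sizes}
\alpha_1=0,\quad\alpha_2\le-c,\quad|\beta_1|\asymp\lambda,\quad\|\mathcal E\|\le CD^p|g'|,\quad gD^{p+1}=o(1).
\end{equation}

\emph{A monotone form.} Define
\[
q=\frac{s/2+\alpha(g)}g|y|^2+\Im\Bigl(\frac{\beta(g)}g\bar y^2\Bigr).
\]
If $y'=i\alpha y+\beta\bar y$ with constants $\alpha\in\R$ and $\beta\in\mathbb C$, then $(|y|^2)'=2\Re(\beta\bar y^2)$ and $(\Im(\beta\bar y^2))'=-2\alpha\Re(\beta\bar y^2)$. Hence only $g'$ and $\mathcal E$ contribute to $q'$. By \eqref{coef} and \eqref{sizes},
\[
\partial_g\frac{s/2+\alpha(g)}g=-\frac s{2g^2}+\alpha_2+o(1),\qquad\partial_g\frac{\beta(g)}g=o(1).
\]
The contribution of $\mathcal E$ is at most
\[
C\Bigl(\frac sg+\lambda+Dg\Bigr)D^p|g'||y|^2=o\Bigl(\frac s{g^2}+1\Bigr)|g'||y|^2.
\]
Since $g'<0$, $s\ge0$ and $\alpha_2\le-c$, we conclude that
\begin{equation}\label{mono}
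q'=(1+o(1))\Bigl(\frac s{2g^2}+|\alpha_2|\Bigr)|g'||y|^2\ge cx^{-2}|y|^2.
\end{equation}
Also $|q|\le Cx|y|^2$. Integrating \eqref{mono} gives
\[
\int_a^bx^{-2}|\bu(x)|^2dx\le C\bigl(a|\bu(a)|^2+b|\bu(b)|^2\bigr).
\]
Together with \eqref{local}, this gives $|\bu(x)|\le Cx\max\{\sqrt a\,|\bu(a)|,\sqrt b\,|\bu(b)|\}$; when $b-a\le1$, this bound follows from \eqref{local} alone. As $X_k$ is large, \eqref{max} follows. In case (i) it holds for all $X_k\le a\le x\le b<\infty$.

\emph{The barrier.} Let $x_1=\lambda^{-2/\gamma}$ and $x_2=(\lambda^2/s)^{1/\gamma}$, with $x_2=\infty$ in case (i). Then $X_k\le x_1$ and $4x_1\le x_2\le X'$. Between $x_1$ and $x_2$ we have $g\le\lambda^2$, $|g'|\le\lambda^2g$ and $s\le2\lambda^2g$. So \eqref{nf} reads $y'=\beta_1g\bar y+o(\lambda g)|y|$. In the real coordinates defined by
\begin{equation}\label{coord}
y=e^{\frac i2\arg\beta_1}(y_1+iy_2),
\end{equation}
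this becomes
\[
y_1'=|\beta_1|gy_1+o(\lambda g)|y|,\qquad y_2'=-|\beta_1|gy_2+o(\lambda g)|y|.
\]
Thus $y_1^2-y_2^2$ is increasing. Where it is nonnegative, $(\log|y_1|)'\ge c\lambda g$, and where it is nonpositive, $(\log|y_2|)'\le-c\lambda g$. For $x_1\le a\le x\le b\le x_2$, it follows that
\begin{equation}\label{hyp}
|\bu(x)|\le C\max\bigl\{e^{-c\lambda(x^{1-\gamma}-a^{1-\gamma})}|\bu(a)|,\ e^{-c\lambda(b^{1-\gamma}-x^{1-\gamma})}|\bu(b)|\bigr\}.
\end{equation}
Since $\ell\ge2x_1$ and $\ell^{\gamma-1}=o(\lambda)$, we also have
\begin{equation}\label{G}
x^2\le G(x)\quad(x\le\ell),\qquad Cx_1^2e^{-c\lambda(x^{1-\gamma}-x_1^{1-\gamma})}\le G(x)\quad(x\ge\ell).
\end{equation}

\emph{Proof of (i).} Take solutions with $|\bu(X_k)|=1$ and $y_1(b)=0$, and let $b\to\infty$ along a subsequence. The limit $\varphi$ satisfies
\begin{equation}\label{cone}
|y_1(x)|\le|y_2(x)|,\qquad x\ge x_1.
\end{equation}
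Hence $|\bphi(x)|\le Ce^{-c\lambda(x^{1-\gamma}-x_1^{1-\gamma})}|\bphi(x_1)|$ for $x\ge x_1$. Letting $b\to\infty$ in \eqref{max} gives the second bound in \eqref{phi1}. The first then follows from \eqref{G}, and it implies the upper bound in \eqref{phi2}.

For $X_k\le x\le\lambda^{-1/2}$ we have $\lambda=o(g)$, so $q=(1+o(1))\alpha_2g|y|^2$. By \eqref{mono}, $q'/q=(1+o(1))g'/g\ge\frac32g'/g$. Thus $|q|g^{-3/2}$ is nondecreasing, and $|\bphi(x)|^2\ge cg(x)^{1/2}\ge cx^{-1/2}$ on this interval. By \eqref{local}, $\int_{X_k}^\infty\varphi^2\ge c\lambda^{-1/4}\ge\lambda^{-1/5}$.

\emph{Proof of (ii).} Let $v$ minimize $|\bv(X')|$ subject to $|\bv(X_k)|=1$. Then $|\bv(X')|\le1$, and \eqref{max} gives $|\bv|\le X'^2$ on $[X_k,X']$. Note that $\log X'=o(B)$. By the choice of $L_2$,
\[
\lambda x_2^{1-\gamma}=\lambda^{1+2\kappa}s^{-\kappa}\ge\lambda^{-5(\kappa-\kappa_4)}B.
\]
So \eqref{hyp} on $[x_1,x_2]$ gives $|\bv(x_*)|\le e^{-3B}$ at $x_*=x_2/2$. Therefore $\|T(x_*,X_k)\|\ge e^{3B}$. On the other hand, \eqref{max} implies $\|T(x_*,X_k)\|\le X'^2\|T(X',X_k)\|$. Hence
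\[
|\bv(X')|=\|T(X',X_k)\|^{-1}\le e^{-2B}.
\]
Now \eqref{max} gives $|\bv|\le e^{-B}$ on $[x_*,X']$ and $|\bv(x)|\le x^2$ on $[X_k,x_*]$. Combining the latter with \eqref{hyp} on $[x_1,x_*]$ and with \eqref{G} proves \eqref{v1}.
\end{proof}

\begin{defn}
We say that $k$ is \emph{trapping} for $W\in\mathcal B$ if \eqref{trap} holds for some compact interval $I\subset(0,\infty)$.
\end{defn}

For fixed $k$, this is an open condition on $W$. Since $V$ is bounded, \eqref{eq} is limit point at infinity. So if $k$ is trapping, the $L^2$ solutions at $E_k$ are exactly the multiples of $\varphi$. The next lemma says that $\varphi$ turns by $\pi$ when the phase of $\hat W(k)$ turns by $2\pi$.

\begin{lemma}\label{Lwind}
Let $\mathcal K\subset\mathcal B$ be compact, and let $k$ be trapping for all $W\in\mathcal K$. Then there is a continuous function $\Xi\colon\mathcal K\to\R$ such that
\[
\arg\bphi(0)\equiv\tfrac12\arg\hat W(k)+\Xi(W)\pmod\pi.
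\]
\end{lemma}

\begin{proof}
If $W_n\to W$ in $\mathcal K$, then by \eqref{phi1} every limit point of the corresponding solutions $\varphi$ is a normalized $L^2$ solution for $W$. So $\varphi$ depends continuously on $W$, up to sign.

Fix $x$ so large that \eqref{cone} holds at $x$ for all $W\in\mathcal K$. By \eqref{coord}, the class of $\arg y(x)-\frac12\arg\beta_1$ modulo $\pi$ has a unique representative in $[\frac\pi4,\frac{3\pi}4]$, which is continuous in $W$. Also $\arg\beta_1=\arg\hat W(k)+\frac\pi2$.

The real-linear map $M_W\colon y(x)\mapsto\bu(0)$ is defined for all $W\in\mathcal B$. It is continuous in $W$ and preserves orientation, so it induces a map of degree one on the circle $\R/\pi\Z$ of lines. As $\mathcal B$ is convex, $\arg(M_Wy)-\arg y$ has a continuous real-valued lift on $\mathcal B\times(\R/\pi\Z)$. Adding these contributions gives $\Xi$.
\end{proof}

\section{Existence of singular continuous spectrum}\label{S6}

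Fix $\theta$, and write $H_W$, $\mu_W$ for the operator and the spectral measure corresponding to \eqref{V}. We will use the Poincar\'e--Miranda theorem \cite{Miranda}: a continuous map from a box in $\R^n$ to $\R^n$ has a zero if, for each $i$, its $i$-th component has opposite signs on the two faces orthogonal to the $i$-th axis.

\begin{defn}
A \emph{configuration} $(W;k_1,\dots,k_J)$, $J\ge0$, consists of a trigonometric polynomial $W\in\mathcal B$ with $\|W\|_h<R$ and distinct vectors $k_j$ such that each $k_j$ is trapping for $W$ and each $E_{k_j}$ is an eigenvalue of $H_W$.
\end{defn}

The energies $E_{k_j}$ are distinct, since the numbers $k_j\cdot\omega$ are distinct and positive. Denote the eigenfunctions by $\psi_j=u_{E_{k_j}}$. We first find perturbations which act on them independently.

\begin{lemma}\label{Ldual}
For any configuration, there are real trigonometric polynomials $P_1,\dots,P_J$ of mean zero such that
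\[
\int_0^\infty g(x)P_i(\omega x)\psi_j(x)^2\,dx=\delta_{ij}.
\]
\end{lemma}

\begin{proof}
Otherwise there are real $c_j$, not all zero, such that the Fourier transform of the integrable function $g\sum c_j\psi_j^2$ vanishes on the dense set $\{n\cdot\omega\mid n\ne0\}$. Then $\sum c_j\psi_j^2=0$. The function $F=\psi_j^2$ satisfies $F'''-4VF'-2V'F=-4E_{k_j}F'$. So $\sum c_jE_{k_j}\psi_j^2$ is constant, and being integrable, it is zero. By iteration, $\sum c_jE_{k_j}^n\psi_j^2=0$ for all $n\ge0$. Since the energies are distinct, all $c_j$ vanish, a contradiction.
\end{proof}

The following lemma is the inductive step of the construction.

\begin{lemma}\label{Lsplit}
Assume the hypotheses of Theorem~\ref{T2}. Let $(W;k_1,\dots,k_J)$ be a configuration, let $\varepsilon>0$, and let $O\subset(0,\infty)$ be a nonempty open interval. Then there is a configuration
\[
(\tilde W;\,k_0^-,\,k_1^-,k_1^+,\dots,k_J^-,k_J^+)
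\]
such that $\|\tilde W-W\|_h<\varepsilon$, $E_{k_0^-}\in O$, and for $1\le j\le J$,
\[
|E_{k_j^\pm}-E_{k_j}|<\varepsilon,\qquad\biggl|\frac{2\mu_{\tilde W}(\{E_{k_j^\pm}\})}{\mu_W(\{E_{k_j}\})}-1\biggr|<\varepsilon.
\]
\end{lemma}

\begin{proof}
Take the $P_j$ from Lemma~\ref{Ldual}. Choose $k_0$ outside the Fourier supports of $W$ and the $P_j$, with $k_0\cdot\omega>0$ and $E_{k_0}\in O$. Let $m$ be a short vector, and put
\[
s=m\cdot\omega,\qquad k_j^-=k_j+m,\qquad E_j^-=E_{k_j^-},\qquad X_j^-=X_{k_j^-}\qquad(0\le j\le J).
\]
We will take $s$ small. In this proof, constants may depend on the given configuration, on the $P_j$ and on $k_0$. The notation $o(\cdot)$ refers to $s\to0$ and is uniform in all the parameters introduced below.

\medskip\noindent\emph{Step 1: moving the states to $E_j^-$.}
For $t\in[-s^{1/8},s^{1/8}]^J$, let
\[
W_t=W+2s^{1/4}\cos(k_0\cdot\vartheta)+\sum_{i=1}^Jt_iP_i.
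\]
For $1\le j\le J$ and small $s$, Lemma~\ref{Lkey}(ii) applies to $W_t$, $k_j$ and $m$, with $\lambda\asymp1$. Let $v_j$ be the most contracted solution on $[X_{k_j},X_j^-]$ at energy $E_j^-$, rescaled so that $|\bv_j(0)|=1$. Since $X_{k_j}$ is fixed,
\begin{equation}\label{dom}
|\bv_j(x)|\le Ce^{-cx^{1-\gamma}}+Ce^{-s^{-\kappa_4}}\quad(0\le x\le X_j^-),\qquad|\bv_j(X_j^-)|\le Ce^{-s^{-\kappa_4}}.
\end{equation}
By \eqref{wr}, \eqref{dom} and $E_j^--E_{k_j}=O(s)$,
\[
[\psi_j,v_j](0)=\sum_{i=1}^Jt_i\int_0^{X_j^-}g(x)P_i(\omega x)\psi_jv_j\,dx+O(s^{1/4}).
\]
In particular this is $o(1)$, so we can fix the sign of $v_j$ by requiring $\bv_j(0)=e^{i\theta}+o(1)$. Then $v_j$ is continuous in $t$, and $v_j\to\psi_j$ locally uniformly as $s\to0$. By \eqref{dom} and $X_j^-\le s^{-C}$,
\begin{equation}\label{conv}
\|v_j-\psi_j\|_{L^2(0,X_j^-)}=o(1).
\end{equation}
Therefore
\begin{equation}\label{move}
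[\psi_j,v_j](0)=t_j+o(s^{1/8}).
\end{equation}
By the Poincar\'e--Miranda theorem, all $J$ Wronskians vanish for some $t$. Denote this $W_t$ by $W^*$. From now on $v_j$ refers to $W^*$, so that $\bv_j(0)=e^{i\theta}$.

\medskip\noindent\emph{Step 2: a family of perturbations.}
Put
\[
\lambda_{\max}=e^{-s^{-\kappa_1}},\qquad\xi=e^{-s^{-\kappa_2}},\qquad\lambda_{\min}=e^{-s^{-\kappa_3}},\qquad\Lambda_j=|\bv_j(X_j^-)|^{-1}.
\]
By \eqref{dom}, each term of the list
\begin{equation}\label{scales}
s,\quad\lambda_{\max},\quad\xi,\quad\lambda_{\min},\quad\Lambda_j^{-1}
\end{equation}
is, for small $s$, smaller than any fixed power of the preceding one. For $1\le j\le J$, use Lemma~\ref{Lshort}(ii) to choose a short vector $m_j$ with
\[
\xi/\Lambda_j\le\Delta_j:=m_j\cdot\omega\le2\xi/\Lambda_j.
\]
Put $k_j^+=k_j^-+m_j$, $E_j^+=E_{k_j^+}$, $X_j^+=X_{k_j^+}$ and $\lambda_j^+=\exp(-\Delta_j^{-\kappa_1})\le\lambda_{\max}$. Note that $E_j^+-E_j^-\asymp\Delta_j$. Consider
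\begin{equation}\label{family}
\tilde W=W^*+\sum_{j=1}^Jt_jP_j+\sum_{j=0}^J2\lambda_j^-\cos(k_j^-\cdot\vartheta+\phi_j^-)+\sum_{j=1}^J2\lambda_j^+\cos(k_j^+\cdot\vartheta+\phi_j^+).
\end{equation}
Here $\lambda_0^-=\lambda_{\max}$, and the free parameters are the real phases $\phi_j^\pm$ together with
\[
t_j\in[-\lambda_{\max}^{1/2},\lambda_{\max}^{1/2}],\qquad\lambda_j^-\in[\lambda_{\min},\lambda_{\max}]\qquad(1\le j\le J).
\]
Since $|k_j^-|\le2s^{-\nu}$, $|k_j^+|\le2\Delta_j^{-\nu}$ and $\rho\nu<\kappa_1$, we have $\|\tilde W-W\|_h=o(1)$.

The numbers $k_j^\pm\cdot\omega=k_j\cdot\omega+o(1)$ are positive and distinct, and $|k_j^\pm|\to\infty$. So the Fourier coefficient of $\tilde W$ at $k_j^\pm$ is $\lambda_j^\pm e^{i\phi_j^\pm}$. Its coefficient at $k_0$ is $s^{1/4}$, and its coefficients at $k_1,\dots,k_J$ stay away from zero. By Lemma~\ref{LGamma}, applied to $(k_j,m)$ and to $(k_j^-,m_j)$, all the vectors $k_j^\pm$ are trapping for $\tilde W$. Let $\varphi_j^\pm$ be the corresponding $L^2$ solutions from Lemma~\ref{Lkey}(i).

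By \eqref{scales}, Lemma~\ref{Lkey}(ii) applies to $\tilde W$, $k_j^-$ and $m_j$. Let $f_j$ be the most contracted solution on $[X_j^-,X_j^+]$ at energy $E_j^+$. Finally, let $u_j^\pm$ be the solution $u_E$ for $\tilde W$ at $E=E_j^\pm$. Our goal is to make $u_j^\pm$ proportional to $\varphi_j^\pm$. In the next two steps we fix $j\ge1$ and mostly omit it from the notation.

\medskip\noindent\emph{Step 3: solutions on $[0,X^-]$.}
Consider first $W^*$ at energy $E^-$. By \eqref{max}, and since $X_{k_j}$ is fixed, there is $N\le s^{-C}$ such that every solution obeys
\begin{equation}\label{max2}
|\bu(x)|\le N\max\{|\bu(a)|,|\bu(b)|\},\qquad0\le a\le x\le b\le X^-.
\end{equation}
In particular $\|T(x,0)\|\le N\|T(X^-,0)\|\le CN\Lambda$, so $|\bv(X^-)|\le CN|\bv(x)|$. Using \eqref{max2} with $b=X^-$, we get $|\bv(x_2)|\le CN^2|\bv(x_1)|$ for $x_1\le x_2\le X^-$.

Let $z$ be the solution with $|\bz(0)|=1$ and $[z,v]=1$. Then $|\bz|\ge1/|\bv|\ge c$, so $|\bz(X^-)|\asymp\Lambda$. Using \eqref{max2} with $a=0$, we get $|\bz(x_1)|\le CN|\bz(x_2)|$ for $x_1\le x_2\le X^-$.

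Passing from $(W^*,E^-)$ to $(\tilde W,E^\pm)$ changes $V-E$ by $O(\lambda_{\max}^{1/2})$, which is smaller than any power of $s$. Lemma~\ref{Lstab} therefore gives solutions $v^\pm,z^\pm$ for $(\tilde W,E^\pm)$ such that $\bv^\pm(X^-)$ is a real multiple of $\bv(X^-)$, $\bz^\pm(0)=\bz(0)$, and
\[
|\bv^\pm-\bv|=o(|\bv|),\qquad|\bz^\pm-\bz|=o(|\bz|)\qquad\text{on }[0,X^-].
\]
Multiplying $v^\pm$ by a factor $1+o(1)$, we arrange that $\bv^\pm(0)=\bv(0)-\zeta^\pm\bz(0)$. The real numbers $\zeta^\pm$ depend continuously on the parameters, and
\begin{equation}\label{decomp}
u^\pm=v^\pm+\zeta^\pm z^\pm.
\end{equation}
Integrate \eqref{wr} over $[0,X^-]$ for the pairs $(v^\pm,v)$ and $(v^-,v^+)$. The Wronskians vanish at $X^-$, and at $0$ they equal $-\zeta^\pm$ and $\zeta^+-\zeta^-$, respectively. With \eqref{conv} and Lemma~\ref{Ldual}, this gives
\begin{equation}\label{zeta}
\zeta^\pm=t_j+o(\lambda_{\max}^{1/2}),\qquad\zeta^--\zeta^+=(E^+-E^-)\bigl(\|\psi\|^2+o(1)\bigr).
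\end{equation}
Define the continuous functions
\[
r^\pm=|\bu^\pm(X^-)|,\qquad\din=\frac{[u^-,u^+](X^-)}{r^-r^+}.
\]

Suppose now that
\begin{equation}\label{sym}
\zeta^-+\zeta^+=0.
\end{equation}
Then $\zeta^-=-\zeta^+\asymp\Delta\asymp\xi/\Lambda$ by \eqref{zeta}. So $|\zeta^\pm\bz(X^-)|\asymp\xi$, whereas $|\bv^\pm(X^-)|\le2/\Lambda=o(\xi)$. By \eqref{decomp},
\begin{equation}\label{opp}
r^\pm\asymp\xi,\qquad\bu^+(X^-)=-\bu^-(X^-)+o(\xi).
\end{equation}
Also $\|\zeta^\pm z^\pm\|_{L^2(0,X^-)}\le s^{-C}\xi=o(1)$, so
\begin{equation}\label{inner}
\|u^\pm-\psi\|_{L^2(0,X^-)}=o(1).
\end{equation}
Since $[u^-,u^+](0)=0$, \eqref{wr} shows that under the condition \eqref{sym},
\begin{equation}\label{din}
\din=(E^+-E^-)\frac{\|\psi\|^2+o(1)}{r^-r^+}\asymp\Delta\xi^{-2}.
\end{equation}

\medskip\noindent\emph{Step 4: solutions on $[X^-,X^+]$.}
This step does not assume \eqref{sym}. Write $\varphi=\varphi^-$, $\ell=(\lambda^-)^{-L_1}$ and $b=\ell^2$. Call a quantity \emph{negligible} if it is $O(\ell^{-n})$ for every $n$. By \eqref{scales}, $\Delta$ is negligible, and $X^-<b<X^+$.

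By \eqref{phi1}, Lemma~\ref{Lstab} applies to $\varphi$ on $[X^-,b]$ with $N=\ell^4$. It gives a solution $\tilde\varphi$ at energy $E^+$ such that $\tilde\bphi-\bphi$ is negligible on $[X^-,b]$. By \eqref{phi1} and \eqref{v1}, $\tilde\bphi(b)$ and $\bff(b)$ are negligible, and hence so is the constant $[\tilde\varphi,f]$. Since $|\bphi(X^-)|=|\bff(X^-)|=1$, we can fix the sign of $f$ relative to $\varphi$ so that $\bff(X^-)-\bphi(X^-)$ is negligible.

Now $f-\tilde\varphi$ is a solution at energy $E^+$ with negligible data at both ends of $[X^-,b]$. By \eqref{max}, it is negligible throughout this interval. By \eqref{phi1}, \eqref{v1} and $X^+\le\Delta^{-C}$, the norms $\|\varphi\|_{L^2(b,\infty)}$ and $\|f\|_{L^2(b,X^+)}$ are $o(1)$. Therefore
\begin{equation}\label{outer}
\|f-\varphi\|_{L^2(X^-,X^+)}+\|\varphi\|_{L^2(X^+,\infty)}=o(1).
\end{equation}
Define
\[
\dout=[f,\varphi](X^-),\qquad\mathcal N=\int_{X^-}^\infty\varphi^2.
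\]
The number $\dout$ does not depend on the common sign of $f$ and $\varphi$, so it is a continuous function of the parameters. Since $|\bff(X^+)|\le\exp(-\Delta^{-\kappa_4})$, we have $[f,\varphi](X^+)=o(\Delta)$. By \eqref{wr}, \eqref{outer} and \eqref{phi2},
\begin{equation}\label{dout}
\dout=(E^+-E^-)\,\mathcal N\,(1+o(1)),\qquad(\lambda^-)^{-1/5}\le\mathcal N\le(\lambda^-)^{-8L_1}.
\end{equation}

\medskip\noindent\emph{Step 5: choice of the parameters.}
To each parameter we assign a continuous function of all the parameters, which has opposite signs on the two corresponding faces.

To $t_j$ we assign $\zeta_j^-+\zeta_j^+$. By \eqref{zeta}, it has the sign of $t_j$ when $t_j=\pm\lambda_{\max}^{1/2}$.

To $\lambda_j^-$, $j\ge1$, we assign $\dout-\chi(\din)$, where $\chi$ is the nearest point projection of $\R$ onto $[\Delta_j\xi^{-1},\Delta_j\xi^{-3}]$. By \eqref{dout} and \eqref{scales}, this function is negative when $\lambda_j^-=\lambda_{\max}$ and positive when $\lambda_j^-=\lambda_{\min}$.

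For the phases, note that the functions \eqref{family} form a compact subset of $\mathcal B$. Lemma~\ref{Lwind} gives bounded continuous functions $\Xi_j^\pm$ with $\arg\bphi_j^\pm(0)\equiv\frac12\phi_j^\pm+\Xi_j^\pm$ modulo $\pi$. To $\phi_j^-$, $0\le j\le J$, we assign
\[
\tfrac12\phi_j^-+\Xi_j^--\theta.
\]
We restrict the $\phi_j^-$ to an interval $[-A^-,A^-]$ so large that these functions have the required signs.

The solution $f_j$ remains well defined, and continuous up to sign, when each coefficient $\lambda_i^+e^{i\phi_i^+}$ is allowed to range over the closed disk of radius $\lambda_i^+$. Indeed, Lemma~\ref{Lkey}(ii) still applies to $k_j^-$ and $m_j$. This enlarged parameter space is convex, so $\arg\bff_j(0)$ modulo $\pi$ has a continuous real lift $\Theta_j$ on it. The lift is bounded when all $|\phi_i^-|\le A^-$. To $\phi_j^+$ we assign
\[
\tfrac12\phi_j^++\Xi_j^+-\Theta_j,
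\]
and we restrict the $\phi_j^+$ to a large enough interval $[-A^+,A^+]$.

By the Poincar\'e--Miranda theorem, these $4J+1$ functions have a common zero. Fix the corresponding $\tilde W$.

\medskip\noindent\emph{Step 6: eigenvalues and masses.}
The equations for the $\phi_j^-$ say that $\varphi_j^-$ satisfies the boundary condition. So $E_0^-,\dots,E_J^-$ are eigenvalues of $H_{\tilde W}$, and $E_0^-\in O$ for small $s$.

Fix $j\ge1$ again. The equation for $t_j$ is \eqref{sym}, so \eqref{opp}--\eqref{din} hold. In particular $\chi(\din)=\din$, and the equation for $\lambda_j^-$ becomes
\begin{equation}\label{match}
\din=\dout.
\end{equation}
Choose the sign of $\varphi$ so that $u^-=r^-\varphi$, and put $\tilde f=-u^+/r^+$. At the point $X^-$, the unit vectors $\tilde\bff$ and $\bff$ are both within $o(1)$ of $\bphi$, by \eqref{opp} and Step~4. Moreover,
\[
[\tilde f,\varphi](X^-)=\din=\dout=[f,\varphi](X^-).
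\]
Hence these two unit vectors are equal, that is, $u^+=-r^+f$. By the equation for $\phi_j^+$, $f$ is a multiple of $\varphi^+$. So $E^+$ is an eigenvalue too. By \eqref{phi2}, applied to $k^+$,
\begin{equation}\label{tail}
\int_{X^+}^\infty f^2\le|\bff(X^+)|^2(\lambda^+)^{-8L_1}\le\exp\bigl(-2\Delta^{-\kappa_4}+8L_1\Delta^{-\kappa_1}\bigr)=o(1).
\end{equation}
Combining \eqref{inner}, \eqref{outer} and \eqref{tail}, we obtain
\[
\|u^\pm\|^2_{L^2(0,\infty)}=\|\psi\|^2+o(1)+(r^\pm)^2\mathcal N(1+o(1)).
\]
By \eqref{opp}, $r^+/r^-=1+o(1)$. By \eqref{din}, \eqref{dout} and \eqref{match}, $r^-r^+\mathcal N=\|\psi\|^2+o(1)$. Therefore
\[
\|u^\pm\|^2_{L^2(0,\infty)}=2\|\psi\|^2+o(1).
\]
In view of \eqref{mass}, all the claims hold for small enough $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Trigonometric polynomials are dense in $\mathcal A^0_{\rho,h}$. Let $W_0$ be one of them, take $R=\|W_0\|_h+1$, and regard $W_0$ as a configuration with $J=0$. Let $O_1,O_2,\dots$ enumerate the open intervals with positive rational endpoints.

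Apply Lemma~\ref{Lsplit} repeatedly, with $\varepsilon=\varepsilon_n$ and $O=O_n$ at the $n$-th step. This produces $W_n$ and a finite set $\Sigma_n$ of eigenvalues of $H_{W_n}$. It consists of two descendants of each point of $\Sigma_{n-1}$ and one new point $e_n\in O_n$. The number $\varepsilon_1\in(0,\frac14]$ is arbitrary. We choose $\varepsilon_{n+1}\le\varepsilon_n/4$ so small that the intervals
\begin{equation}\label{intervals}
[E-2\varepsilon_{n+1},E+2\varepsilon_{n+1}],\qquad E\in\Sigma_n,
\end{equation}
are disjoint, and that the one centered at $e_n$ lies in $O_n$.

Then $W_n\to W$ in $\mathcal A^0_{\rho,h}$, with $\|W-W_0\|_h<2\varepsilon_1$. The potentials converge uniformly, so the Weyl $m$-functions converge, and $\mu_{W_n}\to\mu_W$ against continuous functions of compact support.

Fix $l$, and let $M=\mu_{W_l}(\{e_l\})>0$. For $n\ge l$, let $\mu_n^*$ be the restriction of $\mu_{W_n}$ to the $2^{n-l}$ descendants of $e_l$ in $\Sigma_n$. For $n'\ge n$, the measure $\mu_{n'}^*$ is carried by the $2^{n-l}$ intervals \eqref{intervals} centered at these descendants. Since $\sum\varepsilon_i\le\frac13$, it gives each of them a mass between $\frac12M2^{l-n}$ and $2M2^{l-n}$. The intervals are closed and disjoint, so a weak limit point $\mu^*$ of the sequence $\mu^*_{n'}$ has the same properties, for every $n$.

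It follows that $\mu^*$ is nonzero, has no atoms, and is supported in $O_l$. Its support has Lebesgue measure at most $2^{n-l}\cdot4\varepsilon_{n+1}\to0$. Finally, $\mu_n^*\le\mu_{W_n}$ implies $\mu^*\le\mu_W$. So the singular continuous part of $\mu_W$ gives positive weight to every $O_l$. Since the essential spectrum is $[0,\infty)$, we get $\sigma_\singc(H_W)=[0,\infty)$.

The equality $\sigma_\ac(H_W)=[0,\infty)$ is a case of \cite{Lukic14}. It was also obtained, for all $\gamma\in(0,1)$, in the first part of the proof of Theorem~\ref{T1}.
\end{proof}

The Roth condition was used only to choose the vectors $m_j$ in Step~2. To move an eigenvalue without splitting it, Lemma~\ref{Lshort}(i) is enough.

\begin{proof}[Proof of Theorem~\ref{T3}]
For $J=0$, the proof of Lemma~\ref{Lsplit} involves no $m_j$, so it remains valid. Thus every trigonometric polynomial of mean zero can be approximated by configurations with $J=1$.

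Given such a configuration $(W;k_1)$, take a short $m$ with $s=m\cdot\omega$ small. With the notation of Lemma~\ref{Lsplit}, consider
\[
\tilde W=W+tP_1+2\lambda_{\max}\cos(k_1^-\cdot\vartheta+\phi),\qquad|t|\le s^{1/8},\quad\phi\in\R.
\]
As in Step~2, $\|\tilde W-W\|_h=o(1)$ and $k_1^-$ is trapping for $\tilde W$. Let $\varphi$ be its $L^2$ solution, and let $v_1$ be defined as in Step~1, with $\tilde W$ in place of $W_t$. The estimates \eqref{dom}--\eqref{move} hold for this family, even if the coefficient $\lambda_{\max}e^{i\phi}$ ranges over the disk of radius $\lambda_{\max}$. In particular, $\arg\bv_1(0)=\theta+o(1)$.

By \eqref{move}, Lemma~\ref{Lwind} and the Poincar\'e--Miranda theorem, we can choose $(t,\phi)$ so that $v_1$ satisfies the boundary condition and is a multiple of $\varphi$. Then $(\tilde W;k_1^-)$ is a configuration. The estimate \eqref{tail}, with $s$ in place of $\Delta$, and \eqref{conv} show that its eigenfunction satisfies $\|v_1\|^2=\|\psi_1\|^2+o(1)$.

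Iterating with summable errors, we obtain $W_n\to W_\infty$, as close to $W$ as we wish. The corresponding eigenvalues $e_n$ increase strictly to a limit $E$, and the eigenfunctions $u_{e_n}$ have bounded $L^2$ norms. These eigenfunctions converge locally uniformly to the solution $u_E$ for $W_\infty$. By Fatou's lemma, $E$ is an eigenvalue of $H_{W_\infty}$.

To ensure that $E\notin S$, go through the points of $S$ one at a time. After at most one more step, $e_n$ differs from the point under consideration. We then take all later steps so small that $E$ differs from it as well.
\end{proof}

\end{document}
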